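\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title[The $\delta$-stable De Giorgi theorem]{The $\delta$-stable De Giorgi theorem for the Allen--Cahn equation in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stability of an entire Allen--Cahn solution is equivalent to a weighted Hardy inequality for the deficit in Modica's estimate. We show that in $\R^3$ the constant in this inequality plays no role: if it holds with an arbitrarily small constant $\delta>0$ in place of $1$, then the solution is one-dimensional. No energy or Morse index bound is assumed. Whereas stable solutions are one-dimensional up to dimension seven, this stronger statement fails in every dimension $n\geq4$. We also show that a complete embedded $\delta$-stable minimal surface in $\R^3$ is a plane for every $\delta>0$, as conjectured by Meeks, P\'erez and Ros. The proof recovers the lost constant from embeddedness. The width of the gap between adjacent sheets is an approximate positive Jacobi field, and only boundedly many sheets in each Whitney ball have no close neighbour.
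\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the rigidity of entire solutions of
\begin{equation}\label{ac}
-\Delta v=v-v^3,\qquad v:\R^n\to(-1,1).
\end{equation}
Apart from the constants $\pm1$, every bounded entire solution takes values in $(-1,1)$. We write $q(t)=\tanh(t/\sqrt2)$ and call $v$ \emph{planar} if $v(x)=q(e\cdot x-a)$ for a unit vector $e$ and $a\in\R$. The solution is stable if
\[
Q_v(f)=\int\bigl(|\nabla f|^2+(3v^2-1)f^2\bigr)
\]
is nonnegative on compactly supported functions.

De Giorgi's conjecture on monotone solutions was proved by Ghoussoub and Gui \cite{GG} for $n=2$, by Ambrosio and Cabr\'e \cite{AC} for $n=3$, and by Savin \cite{Sav} for $n\leq8$ under a condition at infinity. Its stable version in $\R^3$ was settled by Liu, Luo, Wang, Wei, Wei and Wu \cite{LLW}, and independently by Chan, Fern\'andez-Real, Figalli, Florit-Simon and Serra \cite{CFFFS}. Both proofs build on the free boundary work \cite{CFFS} and the estimates of Wang and Wei \cite{WW}. The preprint \cite{OAI} then classified stable solutions for $n\leq7$, which is the optimal range \cite{PW}. Gui, Jin, Liu, Wang, Wei and Zhao \cite{GJL} extended its energy bound to solutions of finite Morse index in all dimensions.

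These results use stability with its exact constant, at least outside a compact set. Our purpose is to show that in three dimensions much less is needed. As in \cite{LLW}, put
\[
h=1-v^2,\qquad \theta=q^{-1}(v),\qquad r=1-|\nabla\theta|^2 .
\]
Modica's estimate \cite{Mod} says that $r\geq0$, and an integration by parts gives
\[
Q_v(h\eta)=\int h^2|\nabla\eta|^2-\int h^3r\,\eta^2 .
\]
For $\delta>0$ we call $v$ \emph{$\delta$-stable} if
\begin{equation}\label{dstab}
\delta\int h^3r\,\eta^2\leq\int h^2|\nabla\eta|^2
\qquad\text{for all }\eta\in C^{0,1}_c(\R^n).
\end{equation}
Equivalently, $Q_v(f)\geq-(1-\delta)\int hr f^2$. The case $\delta=1$ is stability, while for $\delta=0$ the inequality holds for every solution. Our main theorem covers the whole range between them.

\begin{theorem}\label{main}
Let $\delta>0$. Every $\delta$-stable solution of \eqref{ac} in $\R^3$ is planar.
\end{theorem}

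For $\delta=1$ this is \cite[Theorem~1.1]{LLW}. That theorem says that $\inf_f Q_v(f)/\int hrf^2$ is negative for every nonplanar solution in $\R^3$. Theorem~\ref{main} says that the infimum always equals $-1$, the lowest value it could have. This is special to low dimensions.

\begin{theorem}\label{sharp}
For every $n\geq4$ there are $\delta>0$ and a $\delta$-stable solution of \eqref{ac} in $\R^n$ which is not one-dimensional.
\end{theorem}

Condition \eqref{dstab} is modelled on a standard notion. A minimal surface with second fundamental form $A$ is called $\delta$-stable if $\delta\int|A|^2\eta^2\leq\int|\nabla\eta|^2$ for all compactly supported $\eta$. Complete two-sided $\delta$-stable minimal surfaces in $\R^3$ are planes when $\delta=1$ \cite{dCP,FCS,Pog}, and more generally when $\delta>1/8$ \cite{Kaw}. For small $\delta$ there are nonflat immersed examples. Meeks, P\'erez and Ros \cite{MPR1} excluded embedded examples of finite genus, and conjectured that the restriction on the genus is unnecessary; see also \cite{MP}. Such surfaces arise as blow-up limits in our proof, so we need to establish their conjecture in $\R^3$.

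\begin{theorem}\label{minimal}
Let $\delta>0$. Every complete, connected, embedded $\delta$-stable minimal surface in $\R^3$ is a plane.
\end{theorem}

We treat only the quartic potential, and we do not determine the best value of $\delta$ in dimensions $4\leq n\leq7$.

Let us describe the proof. From \cite{CFFS,LLW,CFFFS} we take the general scheme. One isolates a cluster of $N$ points where the solution is far from planar, bounds the intrinsic area growth of the zero set around it by Pogorelov's method, and tests with a logarithmic cutoff. For small $\delta$ there are three obstacles. Pogorelov's method needs $\delta>1/8$. The interaction between adjacent layers is no longer compensated by the potential term. Finally, the curvature and separation estimates of \cite{WW} assume stability.

We overcome the first obstacle by using embeddedness. The radius $b$ of the largest ball inscribed between two adjacent sheets is almost a supersolution of the Jacobi equation. Hence a sheet with a close neighbour satisfies a stability inequality whose constant does not depend on $\delta$. This is a quantitative form of the familiar fact that multiple sheets produce a positive Jacobi field; see for instance \cite{MR}. A differential inequality for a related radius is also central in \cite{OAI}. Sheets without a close neighbour occupy volume, so their total error up to distance $T$ from the cluster is $O(N\log T)$. A logarithmic cutoff turns this into a bound $O(N)$ for the total curvature. That bound improves the area estimate, and a second logarithmic cutoff then has energy $o(N)$.

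For the second obstacle we enlarge the test function until its values on adjacent sheets have ratio close to one. The inequality for $b$ controls the cost of doing so. For the third we use a blow-up argument based on Theorem~\ref{minimal}. The linearization at the end of that argument is in the spirit of \cite{WW}.

Section~2 contains preliminary estimates. Section~3 studies the gaps of an embedded surface, and Section~4 transfers \eqref{dstab} to the zero set. The three theorems are proved in Section~5.

\section{Preliminary estimates and comparison with a planar solution}

Throughout, $\Sigma=\{v=0\}$ and $d=\dist(\cdot,\Sigma)$. At regular zeros, $\nu=\nabla v/|\nabla v|$ is the unit normal and $H$ is the mean curvature. We begin with known facts that do not involve stability.

\begin{lemma}\label{basic}
Every solution of \eqref{ac} satisfies $|\nabla\log h|\leq\sqrt2$, $\Delta\theta=-\sqrt2\,vr$, and
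\begin{gather}
\divg(h^2\nabla r)=2h^3r(1-r)-2h^2|D^2\theta|^2,\label{req}\\
\Delta(hr)=(2-h)hr-(hr)^2-2h|D^2\theta|^2.\label{Feq}
\end{gather}
Moreover, with constants depending only on $n$ and $j\geq0$,
\begin{gather}
|D^jr|\leq C_jr,\qquad |D^{j+2}\theta|\leq C_j\sqrt r,\label{harn}\\
e^{-\sqrt2d}\leq h\leq Ce^{-d}.\label{decay}
\end{gather}
\end{lemma}

\begin{proof}
The identities follow by differentiating $v=q(\theta)$; compare \cite[Lemma~2.1]{LLW}. Estimate \eqref{harn} is \cite[Lemma~2.1(1)]{GJL}. The lower bound in \eqref{decay} holds because $|\theta|\leq d$. The upper bound is the standard decay estimate. A solution which is positive on a large ball is close to $1$ at its centre, and $\Delta(1-v)\geq\frac32(1-v)$ wherever $v$ is close to $1$.
\end{proof}

In particular $\Sigma\neq\varnothing$, and $r>0$ everywhere unless $v$ is planar. On $\Sigma\cap\{r\leq1/2\}$ we have $H=\pm\partial_\nu r/(2-2r)$, so \eqref{harn} gives
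\begin{equation}\label{AH}
|A|^2+|H|+|\nabla_\Sigma H|\leq Cr .
\end{equation}
This part of $\Sigma$ has a normal tube of fixed width. Hence
\begin{equation}\label{tube}
\Area(E)\leq C\int_{\{\dist(\cdot,E)<1\}}h^2\qquad\text{for }E\subset\Sigma\cap\{r\leq1/2\}.
\end{equation}

The next lemma collects the first consequences of \eqref{dstab}. Its first assertion is a relative of the Sternberg--Zumbrun inequality \cite{SZ}. We set
\[
\fm=h^3r+h^2|D^2\theta|^2 .
\]

\begin{lemma}\label{growth}
If $v$ is $\delta$-stable in $\R^3$, then
\begin{equation}\label{mstab}
\int\fm f^2\leq C_\delta\int h^2|\nabla f|^2\qquad\text{for all }f\in C_c^{0,1}(\R^3).
\end{equation}
Furthermore, as $R\to\infty$ and uniformly in $x$,
\begin{equation}\label{sub}
\int_{B_R(x)}h^2=o(R^3),\qquad \int_{B_R(x)}\fm=o(R).
\end{equation}
\end{lemma}

\begin{proof}
Multiply \eqref{req} by $f^2$ and use $|\nabla r|\leq2|D^2\theta|$. This gives
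\[
\int h^2|D^2\theta|^2f^2\leq2\int h^3rf^2+4\int h^2|\nabla f|^2,
\]
and \eqref{mstab} follows. In particular $\int_{B_R}\fm\leq CR^{-2}\int_{B_{2R}}h^2\leq CR$.

For fixed $\varrho\geq1$, every ball $B$ of radius $\varrho$ satisfies
\[
\frac1{|B|}\int_Bh^2\leq\frac C\varrho+C_\varrho\int_B\fm .
\]
This is clear if $h^2\leq1/\varrho$ on $B$. Otherwise $h\geq c_\varrho$ on $B$, and we may assume that $\int_B\fm$ is small. Then \eqref{harn} gives $\partial_e\theta\geq1/2$ on $B$ for some unit vector $e$, and we integrate along lines parallel to $e$. Now average the inequality over centres in $B_R(x)$, let $R\to\infty$, and then let $\varrho\to\infty$. This proves the first part of \eqref{sub}, which implies the second.
\end{proof}

We next compare $v$ with the one-dimensional profile near a sheet that has no close neighbour. The lemma holds in every dimension.

\begin{lemma}\label{barrier}
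Given $C_0$, let $s$ be large and let $\sqrt2\log s\leq g\leq10\log s$. Suppose that $\Sigma$ contains a graph $\Gamma$ over $\{|x'|<s^{1/3}\}$, tangent to $\{x_n=0\}$ at the origin, with $|A|\leq C_0/s$ and $|H|\leq C_0/s^2$. Let $t$ be the signed distance to $\Gamma$, positive above it. Assume that $v$ has the sign of $t$ on $\{0<|t|<g,\ |x'|<\log^2s\}$. Then
\[
|v-q(t)|+hr\leq C\bigl(s^{-2}+e^{-\sqrt2(g-|t|)}\bigr)
\quad\text{for }|t|\leq g-1,\ |x'|\leq\tfrac12\log s ,
\]
where $C$ depends only on $n$ and $C_0$.
\end{lemma}

\begin{proof}
We work first on the side $t>0$, where $\phi=q(t)-v\geq0$ by Modica's estimate. Let $\mathcal L=-\Delta+3q(t)^2-1$. Since $|\Delta t|\leq Cs^{-2}(1+|t|)$, we have
\[
\mathcal L\phi-3\phi^2\leq Cs^{-2}.
\]
Consider $G=\{0<t<g-t_0,\ |x'|<\frac12\log^2s\}$, on which $t-x_n\to0$ in $C^1$ as $s\to\infty$. By \eqref{decay}, $\phi\leq Ce^{-\min(t,g-t)}$ there. For bounded $t$ we have $\phi\to0$ by compactness, because $q(x_n)$ is the only bounded positive solution in a half-space with zero boundary values \cite{BCN}. We can therefore fix $t_0$ so that $\phi\leq1/200$ on $G$ for all large $s$.

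A direct calculation gives
\[
-(\sqrt q)''+(3q^2-1)\sqrt q=\tfrac18q^{-3/2}(1-6q^2+21q^4)\geq\tfrac1{14}\sqrt q
\quad\text{on }(0,\infty).
\]
For a constant $M$ to be chosen, put
\[
\Phi=\sqrt{q(t+\tfrac1{200})},\qquad
\Lambda=Ms^{-2}+s^{-3}\sum_{i<n}\cosh\frac{x_i}{20},\qquad
E=\tfrac14e^{-\sqrt2(g-t_0-x_n)} .
\]
For large $s$ we have $\mathcal L\Phi\geq\Phi/25$ and $\mathcal L(\Lambda\Phi)\geq\Lambda\Phi/25$ on $G$. We also have $E\leq1/2$ and $(1-q(t)^2)E\leq Cs^{-2}$, so that $\mathcal L(E-E^2)\geq6E^2-Cs^{-2}$.

The function $\bar\phi=\Lambda\Phi+E-E^2$ exceeds $\phi$ on $\partial G$. On $\{\phi>\bar\phi\}$ we have $\Lambda\Phi\leq1/200$, and therefore
\[
\mathcal L\bar\phi-3\bar\phi^2\geq\tfrac1{100}\Lambda\Phi-Cs^{-2}.
\]
For large $M$ it follows that $\mathcal L(\phi-\bar\phi)\leq\frac3{100}(\phi-\bar\phi)$ on this set. Thus $(\phi-\bar\phi)/\Phi$ has no positive maximum, and $\phi\leq\bar\phi$ on $G$.

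The same argument applies for $t<0$. This proves the bound for $|\phi|$ on $\{|t|\leq g,\ |x'|\leq\log s\}$, the range $|t|\geq g-t_0$ being trivial. Since $|\Delta\phi|\leq C|\phi|+Cs^{-2}$, the same bound holds for $|\nabla\phi|$ in the smaller region. Finally,
\[
hr\leq2\bigl(h-\sqrt2|\nabla v|\bigr)\leq C\bigl(|\phi|+|\nabla\phi|\bigr).\qedhere
\]
\end{proof}

\section{The gaps of an embedded surface}

This section is purely geometric. Let $\Sigma\subset\R^3$ be a closed set whose complement is the disjoint union of two open sets $\Omega_\pm$. Let $\ell\geq0$ be a $1$-Lipschitz function on $\R^3$ which is positive on an open set $U$. For each $x\in U$ we assume that $\Sigma\cap B_{\ell(x)/2}(x)$ is a smooth embedded surface, with $\Omega_+$ on one side and $\Omega_-$ on the other, and that
\[
|A|\leq C_0/\ell(x)\qquad\text{on }\Sigma\cap B_{\ell(x)/2}(x).
\]
Let $\nu$ point into $\Omega_+$. For a small $\eps>0$ define
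\[
b_\pm(y)=\sup\{t:B_t(y\pm t\nu(y))\cap\Sigma=\varnothing\},\qquad
\Sigma_\pm=\{y\in\Sigma\cap U:b_\pm(y)<\eps\ell(y)\}.
\]
We omit the sign when it is fixed. The following lemma gives a stability inequality on $\Sigma_\pm$ which comes from embeddedness alone.

\begin{lemma}\label{gap}
If $\eps\leq\eps_0(C_0)$, the following statements hold for each sign.
\begin{enumerate}
\item The set $\Sigma_\pm$ is open in $\Sigma$, and $b$ is smooth on it with $|\nabla b|\leq1$. For $y\in\Sigma_\pm$, the ball of radius $b(y)$ in the definition touches $\Sigma$ at exactly one other point $y^*=J_\pm y$. This point satisfies $b(y^*)=b(y)$ and $|\nu(y)+\nu(y^*)|\leq C\sqrt\eps$.
\item The map $J_\pm$ is injective, and $J_\pm^2y=y$ whenever defined. Both $J_\pm$ and the map $y\mapsto y\pm b\nu$ distort the metric by a factor $1+O(\eps)$.
\item Let $\mathcal M$ be the image of the latter map, and let a star denote composition with $J_\pm$. Then
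\begin{equation}\label{jacobi}
2\Delta_{\mathcal M}b\leq|H|+|H^*|-(1-C\eps)\,b|A|^2+C\ell^{-1}|\nabla_{\mathcal M}b|^2 .
\end{equation}
\item For every $\varphi\in C_c^{0,1}(\Sigma_\pm)$,
\begin{equation}\label{gapstab}
\int\Bigl(|A|^2+\frac1{10}|\nabla\log b|^2\Bigr)\varphi^2
\leq\frac52\int|\nabla\varphi|^2+2\int\frac{|H|+|H^*|}{b}\,\varphi^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y\in\Sigma_\pm$ and let $m$ be the centre of the ball. Each sheet of $\Sigma$ that meets $B_{2\eps\ell}(y)$ extends as a graph over a disc of radius $c\ell$, with Hessian at most $C/\ell$. Such a graph can touch the ball only once. Since the ball is maximal, it must touch a second sheet. Two disjoint graphs of this kind that pass within $2\eps\ell$ of each other make an angle $O(\sqrt\eps)$ there. The sheets are thus ordered graphs over a common plane. The ball lies between two consecutive ones and touches only these. It is also the maximal ball at $y^*$, because any larger tangent ball contains $y$.

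Near $m$ we therefore have $\dist(\cdot,\Sigma)=\min(d_1,d_2)$, where $d_1,d_2$ are the smooth distances to the two sheets, and $|\nabla d_1+\nabla d_2|\leq C\sqrt\eps$. Hence $\mathcal M$ is locally the smooth surface $\{d_1=d_2\}$, on which $b=d_1=d_2$. The projections from $\mathcal M$ to the sheets have differentials $I-\nabla d_i\otimes\nabla d_i-d_iD^2d_i$. This proves (1) and (2).

The unit normal $\mathbf n$ of $\mathcal M$ is parallel to $\nabla d_1-\nabla d_2$, so $\nabla(d_1+d_2)$ is tangent to $\mathcal M$. Consequently
\[
2\Delta_{\mathcal M}b=\sum_{i=1,2}\bigl(\Delta d_i-D^2d_i(\mathbf n,\mathbf n)\bigr).
\]
The component of $\mathbf n$ orthogonal to $\nabla d_i$ has length $|\nabla_{\mathcal M}b|$. Thus $|D^2d_i(\mathbf n,\mathbf n)|\leq C|\nabla_{\mathcal M}b|^2/\ell$. In terms of the suitably oriented principal curvatures of the $i$th sheet,
\[
\Delta d_i=\sum_j\frac{k_j}{1+bk_j}=\sum_jk_j-b\sum_j\frac{k_j^2}{1+bk_j}.
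\]
Discarding the nonpositive quadratic term of the second sheet gives \eqref{jacobi}. As $b<\eps\ell$, we obtain
\[
(1-C\eps)\bigl(|A|^2+2|\nabla_{\mathcal M}\log b|^2\bigr)
\leq-2\Delta_{\mathcal M}\log b+\frac{|H|+|H^*|}b .
\]
We multiply by $\varphi^2$, integrate over $\mathcal M$, and use $4XY\leq\frac95X^2+\frac{20}9Y^2$ with $X=|\varphi\nabla\log b|$ and $Y=|\nabla\varphi|$. Returning to $\Sigma$ by (2) gives \eqref{gapstab} for small $\eps$.
\end{proof}

To localize to $\Sigma_\pm$ we use
\[
\chi_\pm=\min\Bigl\{1,\Bigl(3-\frac{4b_\pm}{\eps\ell}\Bigr)_+\Bigr\}.
\]
The set $\{b_\pm\leq\frac34\eps\ell\}$ is closed in $\Sigma\cap U$, since a limit of empty balls with two almost antipodal contact points is again such a ball. Hence $\chi_\pm$ is locally Lipschitz on $\Sigma\cap U$, with $|\nabla\chi_\pm|\leq C_\eps/\ell$.

The set where $\chi_\pm\neq1$ is small for a simple reason. For $E\subset\Sigma\cap U$, let $\widetilde E$ be the union of the normal segments of length $\eps\ell/2$ on the chosen side, issuing from $E\cap\{\chi_\pm<1\}$. These segments are disjoint, and the normal Jacobian is at least $1/2$. Therefore, for $0\leq\alpha\leq1$,
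\begin{equation}\label{sparse}
\int_{E\cap\{\chi_\pm<1\}}\ell^{-2-\alpha}\,dA\leq C_\eps\int_{\widetilde E}\ell^{-3-\alpha}\,dx .
\end{equation}

We also need the area comparison that underlies Pogorelov's argument \cite{Pog}.

\begin{lemma}\label{rays}
Let $S\subset\R^3$ be a surface and let $\rho$ be the intrinsic distance to a finite set $Z\subset S$. Let $Y\subset S$, and suppose that each point of $Y\cap\{\rho<s\}$ is joined to $Z$ by a geodesic of length $\rho$. Then
\[
V(s):=\Area(Y\cap\{\rho<s\})\leq\pi|Z|s^2+\frac14\int_S(s-\rho)_+^2|A|^2 .
\]
\end{lemma}

\begin{proof}
Use polar coordinates at the points of $Z$. Follow each ray up to the last time $t_*\leq s$ until which it realizes $\rho$. These coordinates are injective and cover $Y\cap\{\rho<s\}$ up to a null set. The area element $j$ satisfies $j(0)=0$, $j'(0)=1$ and, by the Gauss equation, $j''\leq\frac12|A|^2j$. Three integrations give
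\[
\int_0^{t_*}j\,dt\leq\frac{s^2}2+\frac14\int_0^{t_*}(s-t)^2|A|^2j\,dt .
\]
It remains to integrate over the rays.
\end{proof}

If $V(s)\leq Bs^2$ for $s_1\leq s\leq s_2$, where $s_2\geq es_1$, then the logarithmic cutoff between these radii satisfies
\begin{equation}\label{logcut}
\int_Y|\nabla\eta|^2\leq\frac{3B}{\log(s_2/s_1)},\qquad
\eta=\min\Bigl\{1,\frac{(\log(s_2/\rho))_+}{\log(s_2/s_1)}\Bigr\}.
\end{equation}

\section{Test functions near the zero set}

We return to a $\delta$-stable solution in $\R^3$, with $\Omega_\pm=\{\pm v>0\}$. The setting of this section is chosen to serve both the blow-up argument and the final contradiction.

Let $\mathcal O$ be a bounded open set, and let $\ell\geq0$ be $1$-Lipschitz with $\ell\leq T$ on $\mathcal O$. Let $T\geq K_0$ and $R\geq K_0\log T$, where $K_0$ is a large constant. Put
\[
U=\mathcal O\cap\{\ell>R/2\},\qquad\Gamma=\Sigma\cap U .
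\]
We assume that $\ell>2R$ within distance $T/3$ of $\R^3\setminus\mathcal O$, and that
\begin{equation}\label{rhyp}
r\leq C_0\,\ell(x)^{-2}\quad\text{on }\Sigma\cap B_{\ell(x)/2}(x),\qquad\text{for every }x\in U .
\end{equation}
By \eqref{AH}, the results of Section~3 apply. By \eqref{harn}, $\theta$ is $C^2$-close to an affine function on a large ball around each point of $\Gamma$. Hence $b_\pm\geq b_0$ on $\Gamma$, where $b_0\to\infty$ as $K_0\to\infty$.

A function $\eta:\Sigma\to[0,1]$ is \emph{admissible} if it is locally Lipschitz on $\Gamma$, equals one where $\ell\leq2R$, and vanishes within distance $T/4$ of $\R^3\setminus\mathcal O$. No relation is imposed between its values on different sheets.

\begin{proposition}\label{surface}
There are $\kappa\in(0,1/2)$, $K_0$ and $C$, depending only on $\delta$ and $C_0$, such that every admissible $\eta$ satisfies
\[
\int_{\{\ell<R\}}\fm\,dx
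+\int_{\Gamma\cap\{\ell>R\}}\bigl(r+e^{-2\sqrt2b_+}+e^{-2\sqrt2b_-}\bigr)\eta^2
\leq C\int_\Gamma|\nabla\eta|^2+C\mathcal R,
\]
where
\[
\mathcal R=\int_U\Bigl(\frac{\log T}\ell\Bigr)^{2\kappa}\frac{dx}{\ell^3}.
\]
\end{proposition}

\begin{proof}
We shall choose $\lambda\in(3/4,1)$ close to one, then $\kappa$ small, then $\eps$ small, and finally $K_0$ large. Set
\[
L=3\log T,\qquad\tau=T^{-3},\qquad
w_\pm=\chi_\pm\min\{1,(3L/b_\pm)^\kappa\}.
\]
For large $K_0$ we have $w_\pm=1$ wherever $b_\pm\leq3L$. Note that $\tau^2|U|=e^{-2L}|U|\leq\mathcal R$. Together with \eqref{tube}, this allows us to absorb into $\mathcal R$ all the errors of size $\tau^2$ or $e^{-2L}$ below.

\emph{Step 1. Enlargement of $\eta$.}
Starting from $\eta_0=\eta$, define on $\Gamma$
\[
\eta_{k+1}=\max\{\eta,\ \lambda w_+\,\eta_k\circ J_+-\tau,\ \lambda w_-\,\eta_k\circ J_--\tau\},
\]
and let $\eta_{k+1}=\eta$ on $\Sigma\setminus\Gamma$. A value $\eta_k(y_0)>\eta(y_0)$ comes from a chain $y_{i+1}=J_\pm y_i$, $0\leq i<p$, with $\eta(y_p)>0$ and $\lambda^p\prod_i w_\pm(y_i)>\tau$. Thus $p\leq C_\lambda\log T$, and the iteration becomes stationary.

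A step with $b\geq\sqrt T$ has $w\leq T^{-\kappa/3}$, so a chain contains at most $9/\kappa$ such steps. Its total length is at most
\[
18\eps T/\kappa+C_\lambda\sqrt T\log T\leq T/8 .
\]
The final function $\xi\geq\eta$ is therefore locally Lipschitz on $\Gamma$ and takes values in $[0,1]$. It equals one where $\ell\leq2R$ and vanishes within distance $T/8$ of $\R^3\setminus\mathcal O$. In particular $\xi^*=\xi$ where $\ell\leq3R/2$, and also within distance $T/16$ of $\R^3\setminus\mathcal O$.

By construction $\lambda w\xi^*\leq\xi+\tau$. Applying this at both $y$ and $y^*$ gives
\begin{equation}\label{ratio}
|\xi^*-\xi|\leq2(1-\lambda)\min(\xi,\xi^*)+2\tau\qquad\text{where }b\leq3L .
\end{equation}

\emph{Step 2. The energy of $\xi$.}
The functions $\varphi_\pm=w_\pm(\xi\circ J_\pm-\xi)_+$ have compact support in $\Sigma_\pm$. Put
\[
\mathcal E=\int_\Gamma|\nabla\xi|^2,\qquad
\mathcal G=\int_{\Gamma\cap\{\ell>R\}}r\xi^2,\qquad
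\mathcal H=\sum_\pm\int|\nabla\log b_\pm|^2\varphi_\pm^2 .
\]
We have $\varphi\leq\xi^*$ and $\varphi\leq2(\xi+\tau)$. Moreover, on $\{\varphi>0\}$,
\[
|\nabla\varphi|\leq|\nabla\xi|+2|\nabla\xi|^*+\kappa|\nabla\log b|\,\varphi+(3L/b)^\kappa|\nabla\chi| .
\]
By \eqref{sparse}, the square of the last term has integral at most $C\mathcal R$ over this set. We insert $\varphi$ in \eqref{gapstab} and use $|H|\leq Cr$. For small $\kappa$ this gives
\begin{equation}\label{Hest}
\mathcal H\leq C_1\mathcal E+C_1\mathcal G/b_0+C\mathcal R .
\end{equation}
Here and below $C_1$ denotes an absolute constant.

Let $\mathcal A_\pm=\{\eta<\xi=\lambda w_\pm\,\xi\circ J_\pm-\tau\}$ and $\mathcal A=\mathcal A_+\cup\mathcal A_-$. Outside $\mathcal A$ we have $\nabla\xi=\nabla\eta$ almost everywhere. On $\mathcal A_\pm$ we have $\xi<\lambda\xi^*$, and hence $w\xi^*\leq\varphi/(1-\lambda)$. Differentiating the equality that defines $\mathcal A_\pm$ gives, for small $\eps$,
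\[
\int_{\mathcal A_\pm}|\nabla\xi|^2\leq\lambda\int_{J_\pm\mathcal A_\pm}|\nabla\xi|^2+C_\lambda\kappa^2\mathcal H+C\mathcal R .
\]
Since $\xi<\xi^*$ on $\mathcal A_\pm$, the sets $\mathcal A_\pm$ and $J_\pm\mathcal A_\pm$ are disjoint. A point of $\mathcal A$ thus belongs to at most one of $J_+\mathcal A_+$ and $J_-\mathcal A_-$. Adding the two inequalities, we find
\[
(1-\lambda)\int_{\mathcal A}|\nabla\xi|^2\leq2\int_\Gamma|\nabla\eta|^2+C_\lambda\kappa^2\mathcal H+C\mathcal R .
\]
We combine this with \eqref{Hest} and take $\kappa$ small in terms of $\lambda$. The result is
\begin{equation}\label{EH}
\mathcal E+\mathcal H\leq C\int_\Gamma|\nabla\eta|^2+C\mathcal G/b_0+C\mathcal R .
\end{equation}

\emph{Step 3. Extension to $\R^3$.}
Let $\psi(t)=\min\{1,(2-t)_+\}$. Consider $x=y\pm t\nu(y)$ with $y\in\Gamma$ and $0\leq t\leq\min\{b_\pm(y),2L\}$. We define
\[
f_0(x)=\psi\Bigl(\frac tL\Bigr)\Bigl[\xi(y)+\psi\Bigl(\frac{b(y)}L-1\Bigr)\beta(x)\bigl(\xi(y^*)-\xi(y)\bigr)\Bigr],
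\]
where $\beta(x)$ is the truncation to $[0,1]$ of
\[
\tfrac12-\nabla\theta(x)\cdot\bigl(\nu(y)-\nu(y^*)\bigr).
\]
The second term in the bracket is absent when $b\geq3L$. At all other points we set $f_0=0$.

We have $\beta=0$ at $t=0$. At the centre of an inscribed ball, the values of $\beta$ coming from $y$ and $y^*$ add up to one, so the two definitions of $f_0$ agree. Hence $f_0$ is locally Lipschitz on $\{\ell\geq R\}$. It equals $\psi(d/L)$ on $\{R\leq\ell\leq5R/4\}$. On this last set we interpolate, linearly in $\ell$, between $1$ and $f_0$. We obtain $f\in C_c^{0,1}(\R^3)$ with $f=1$ on $\{\ell\leq R\}$. The interpolation creates a gradient only where $d\geq L$.

The gradient of the bracket is at most
\[
C_1|\nabla\xi|+C_1\mathbf 1_{\{b\leq3L\}}\Bigl(|\nabla\xi|^*+|\xi^*-\xi|\bigl(|\nabla\log b|+|A|+|A^*|+|D^2\theta(x)|\bigr)\Bigr).
\]
The normal Jacobian lies in $[1/2,2]$. By \eqref{decay}, $\int h^2dt\leq C_1$ along each segment, and $h^2\leq C_1e^{-2L}$ where $d\geq L$. The term containing $\nabla\log b$ is controlled by $\mathcal H$; on $\{\xi^*<\xi\}$ we first change variables by $J_\pm$. For the last three terms we use \eqref{ratio} and \eqref{AH}, noting that $f$ lies between $\xi$ and $\xi^*$ when $t\leq L$ and $b\leq3L$. With $I=\int\fm f^2$, we obtain
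\begin{equation}\label{cost}
\int h^2|\nabla f|^2\leq C_1(\mathcal E+\mathcal H)+C_1(1-\lambda)^2(\mathcal G+I)+C\mathcal R .
\end{equation}

\emph{Step 4. Absorption.}
By \eqref{ratio}, $f\geq\xi(y)/2-2\tau$ for $t\leq L$ and $\ell(y)>R$. By \eqref{harn}, $h^3r\geq c\,r(y)$ for $t\leq1$. Hence $\mathcal G\leq C_1I+C\mathcal R$. We insert \eqref{cost} in \eqref{mstab} and fix $\lambda$, depending only on $\delta$, so that the terms with the factor $(1-\lambda)^2$ are absorbed. We then use \eqref{EH} and take $K_0$ so large that the term $\mathcal G/b_0$ is absorbed as well. This proves
\[
I+\mathcal G\leq C\int_\Gamma|\nabla\eta|^2+C\mathcal R .
\]

It remains to estimate the exponential terms. Where $b>L$ they are part of the error. Where $b\leq L$, consider the broken segment $\gamma$ from $y$ through the centre of the ball to $y^*$. The vector $\nabla\theta$ changes by at least one along $\gamma$, and $\int_\gamma h^{-2}\leq Ce^{2\sqrt2b}$ by \eqref{decay}. The Cauchy--Schwarz inequality gives
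\[
\int_\gamma h^2|D^2\theta|^2\geq ce^{-2\sqrt2b}.
\]
Since $f\geq\xi(y)/2-2\tau$ on $\gamma$, integration in $y$ bounds the exponential terms by $CI+C\mathcal R$.
\end{proof}

The constant in Proposition~\ref{surface} deteriorates as $\delta\to0$. The proposition nevertheless controls the mean curvature terms in \eqref{gapstab}. This yields a second inequality, with a good constant and a larger error. We write
\[
\Theta=R^{-2}\Area\bigl(\Gamma\cap\{\ell\leq3R\}\bigr).
\]

\begin{corollary}\label{three}
If $K_0$ is large enough, every admissible $\eta$ that vanishes within distance $T/3$ of $\R^3\setminus\mathcal O$ satisfies
\[
\int_\Gamma|A|^2\eta^2\leq3\int_\Gamma|\nabla\eta|^2+C\Theta+C\int_U\ell^{-3}dx .
\]
\end{corollary}

\begin{proof}
Let $\varphi=\chi_+\zeta\eta$, where $\zeta=\min\{1,(2\ell/R-3)_+\}$, and put $X=\Theta+\int_U\ell^{-3}$. By \eqref{sparse},
\[
\int_\Gamma|A|^2(\eta^2-\varphi^2)\leq CX,\qquad
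\int_\Gamma|\nabla\varphi|^2\leq\frac{11}{10}\int_\Gamma|\nabla\eta|^2+CX .
\]
Extend $\varphi\circ J_+^{-1}$ by zero. The function $\max\{\eta,\varphi\circ J_+^{-1}\}$ is admissible, so Proposition~\ref{surface} and \eqref{AH} give
\[
\int_\Gamma(|H|+|H^*|)\varphi^2\leq C\int_\Gamma|\nabla\eta|^2+CX .
\]
Now \eqref{gapstab} gives the assertion with the coefficient $\frac{11}4+C/b_0$, which is at most $3$ for large $K_0$.
\end{proof}

\section{Proofs of the classification theorems}

We begin with minimal surfaces, for which the two successive logarithmic cutoffs appear in their simplest form. We use the following known results.
\begin{enumerate}
\item[(a)] A complete connected embedded minimal surface in $\R^3$ with bounded curvature is proper \cite{Ros,MR}.
\item[(b)] If a complete embedded minimal surface in $\R^3$ has unbounded curvature, then rescalings of compact pieces of it converge smoothly, with multiplicity one, to a connected, nonflat, properly embedded minimal surface with bounded curvature \cite{MPR2}.
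\item[(c)] Two disjoint properly immersed minimal surfaces in $\R^3$ are planes \cite{HM}.
\item[(d)] If $|A(z)|\geq1/s$ on a complete minimal surface, then the integral of $|A|^2$ over the intrinsic ball of radius $s/2$ about $z$ is at least an absolute constant $c>0$ \cite{CS,CM}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{minimal}]
Suppose that the surface $\Sigma$ is not a plane. Since $\delta$-stability passes to limits of multiplicity one, (a) and (b) allow us to assume that $\Sigma$ is properly embedded and $|A|\leq1$. Then $\Sigma$ separates $\R^3$, and Section~3 applies with $U=\R^3$ and
\[
\ell(x)=\inf_{y\in\Sigma}\bigl(|x-y|+|A(y)|^{-1}\bigr)\geq1 .
\]
Let $0\leq\eta\leq1$ have compact support $E$. Taking $\varphi=\chi_+\eta$ in \eqref{gapstab} and using \eqref{sparse}, we get
\begin{equation}\label{minthree}
\int|A|^2\eta^2\leq3\int|\nabla\eta|^2+C\int_{\widetilde E}\ell^{-3}dx .
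\end{equation}

We next select a scale. Fix a large $T$, let $\alpha=1/\log T$, and define
\[
n(s,\varrho)=s^{-3}\bigl|\{\ell<s\}\cap B_\varrho\bigr|,\qquad
M(\varrho)=\max_{s\in\{2,4,8,\dots\}}s^{-\alpha}n(s,\varrho).
\]
The function $M$ is nondecreasing, eventually positive, and at most $C\varrho^3$. Hence $M(4\varrho)\leq4^4M(\varrho)$ for arbitrarily large $\varrho$. If $s$ attains $M(\varrho)$, then $s^{3+\alpha}M(\varrho)\leq C\varrho^3$. We can therefore fix such a pair with $T^2s\leq\varrho$. With $N=n(s,\varrho)>0$, we have
\begin{equation}\label{count}
n(t,4\varrho)\leq CN(t/s)^\alpha\qquad\text{for all dyadic }t .
\end{equation}

Let $Z$ be a maximal $s$-separated subset of $\{y\in\Sigma\cap B_{\varrho+s}:|A(y)|>1/s\}$. The balls $B_{2s}(z)$ cover $\{\ell<s\}\cap B_\varrho$. The balls $B_{s/2}(z)$ are disjoint and lie in $\{\ell<2s\}\cap B_{4\varrho}$. Thus $cN\leq|Z|\leq CN$.

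Let $\rho$ be the intrinsic distance to $Z$, and let $V(t)=\Area\{\rho<t\}$. If $E\subset\{\rho\leq T^2s\}$, then $\widetilde E\subset B_{4\varrho}\cap\{\ell<4T^2s\}$. Summing \eqref{count} over dyadic $t\leq8T^2s$ bounds the last term of \eqref{minthree} by $CN\log T$. For $t\leq T^2s$, Lemma~\ref{rays} and \eqref{minthree} with $\eta=(1-\rho/t)_+$ now give
\[
V(t)\leq\tfrac34V(t)+CNt^2\log T .
\]
By \eqref{logcut}, the logarithmic cutoff between $Ts$ and $T^2s$ has energy at most $CN$. So $\delta$-stability gives $\int_{\{\rho<Ts\}}|A|^2\leq CN$, where $C$ now depends on $\delta$.

Returning to Lemma~\ref{rays}, we find $V(t)\leq CNt^2$ for $t\leq Ts$. The logarithmic cutoff between $s$ and $Ts$, together with (d), then yields
\[
cN\leq\int_{\{\rho<s\}}|A|^2\leq\frac{CN}{\log T}.
\]
The constants do not depend on $T$, so this is impossible for large $T$.
\end{proof}

We can now show that $r$ decays quadratically away from the zeros where it is large. This takes the place of the Wang--Wei estimates.

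\begin{proposition}\label{quad}
There is $s_0=s_0(\delta)$ with the following property. If $v$ is a nonplanar $\delta$-stable solution in $\R^3$, then $Z_*=\{y\in\Sigma:r(y)\geq s_0^{-2}\}$ is nonempty, and
\[
r(y)\dist(y,Z_*)^2\leq4s_0^2\qquad\text{for every }y\in\Sigma .
\]
\end{proposition}

\begin{proof}
We claim that the following holds for large $s_0$. Whenever $y\in\Sigma$ and $r(y)=s^{-2}$ with $s\geq s_0$, there is a zero in $B_{s_0s}(y)$ at which $r>4s^{-2}$. Iterating the claim, we reach $Z_*$ after travelling at most $2s_0s$, which proves the proposition.

If the claim fails, there is a sequence of $\delta$-stable solutions and numbers $s=s_j\to\infty$ such that
\[
v(0)=0,\qquad r(0)=s^{-2},\qquad r\leq4s^{-2}\quad\text{on }\Sigma\cap B_{js}.
\]
For fixed $\varrho$ we apply Proposition~\ref{surface} with $\ell\equiv T=s$, $R=s/4$ and $\mathcal O=B_{(\varrho+1)s}$. For Lipschitz functions $\eta:\Sigma\to[0,1]$ supported in $B_{\varrho s}$, it gives
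\begin{equation}\label{blow}
\int_\Sigma\bigl(|A|^2+e^{-2\sqrt2b_+}+e^{-2\sqrt2b_-}\bigr)\eta^2\leq C\int_\Sigma|\nabla\eta|^2+o(1),
\end{equation}
with $C$ independent of $\varrho$.

By \eqref{AH}, the surfaces $s^{-1}\Sigma$ have bounded curvature, and their mean curvature tends to zero with bounded gradient. Schauder estimates give uniform $C^{2,1/2}$ bounds for the local sheets. A subsequence therefore converges, sheetwise in $C^2$, to a minimal lamination of $\R^3$ with bounded curvature.

Suppose that a leaf $S$ is not flat. By (a) and (c), it is proper and is the only leaf. Over each compact connected piece of $S$, the surface $s^{-1}\Sigma$ is then a finite covering. We test \eqref{blow} with $\zeta(\cdot/s)$, where $\zeta\in C_c^\infty(\R^3;[0,1])$, and divide by the number of sheets. In the limit, $S$ is $C^{-1}$-stable, contrary to Theorem~\ref{minimal}. Hence $s|A|\to0$ uniformly on $\Sigma\cap B_{\varrho s}$, for each $\varrho$.

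In particular, the component $\Gamma_0$ of $\Sigma\cap B_{\varrho s}$ through the origin is an almost flat graph. In \eqref{blow} take a logarithmic cutoff on $\Gamma_0$ which vanishes on all other components. Letting $j\to\infty$ and then $\varrho\to\infty$ shows that
\[
\int_{\Gamma_0\cap B_s}e^{-2\sqrt2b_\pm}\to0 .
\]
By \eqref{jacobi}, the function $E=e^{-2\sqrt2b_\pm}$ satisfies $\Delta_{\mathcal M}E\geq-Cs^{-2}E$. Give $\Gamma_0$ the metric of $\mathcal M$ on $\Sigma_\pm$ and the induced metric elsewhere. Then $\max\{E,s^{-3}\}$ is a weak subsolution of the same uniformly elliptic inequality on $\Gamma_0$. The local maximum estimate \cite[Chapter~8]{GT} yields
\[
\sup_{\Gamma_0\cap B_{s/2}}e^{-2\sqrt2b_\pm}=o(s^{-2}).
\]
There are no zeros on the normal segments of length $2b_\pm$. After a rotation, Lemma~\ref{barrier} therefore applies with a number $g$ such that $e^{-\sqrt2g}=o(s^{-2})$.

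On each fixed ball we now have $s^2hr\leq C+o(1)$, with $C$ independent of the ball, and $\theta-t=O(s^{-2})$. Since $s|A|\to0$, it follows that $s(\theta-x_3)\to0$ locally uniformly. By \eqref{harn}, $sD^3\theta$ is locally bounded, so $sD^2\theta\to0$ locally uniformly. Using \eqref{harn} and \eqref{Feq}, we see that a subsequence of $s^2hr$ converges to a bounded function $F\geq0$ on $\R^3$ with
\[
F(0)=1,\qquad\Delta F=\bigl(1+q(x_3)^2\bigr)F\geq F .
\]
The maximum principle excludes such a function. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $v$ is not planar, and let $Z_*$ be as in Proposition~\ref{quad}. By \eqref{harn}, $\int_{B_1(z)}\fm\geq c$ for every $z\in Z_*$. In this proof $c$ and $C$ depend only on $\delta$. Fix $K_1\geq K_0$, let $T$ be large, and put $R=K_1\log T$.

We isolate a cluster as in \cite{LLW}. Every component of $\bigcup_{z\in Z_*}B_{2T}(z)$ is bounded, since an unbounded one would force $\int_{B_\varrho}\fm$ to grow linearly in $\varrho$, contrary to \eqref{sub}. Let $K$ be the part of $Z_*$ in one component, and let $N$ be the cardinality of a maximal $2$-separated subset of $K$. We set
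\[
\ell=\dist(\cdot,K),\qquad\mathcal O=\{\ell<T\}.
\]
Since $\dist(K,Z_*\setminus K)\geq4T$, Proposition~\ref{quad} gives \eqref{rhyp} with $C_0=16s_0^2$. We are thus in the setting of Section~4.

For $t\geq1$, the set $\{\ell\leq t\}$ is covered by $N$ balls of radius $3t$. Hence
\begin{equation}\label{sizes}
\int_{\{\ell<R\}}\fm\geq cN,\qquad
\int_U\ell^{-3}\leq CN\log T,\qquad
\mathcal R\leq CNK_1^{-2\kappa}.
\end{equation}
Moreover, \eqref{tube} and \eqref{sub} give
\begin{equation}\label{Theta}
\frac\Theta{N\log T}\to0\qquad\text{as }T\to\infty\text{ with }K_1\text{ fixed}.
\end{equation}

Let $Z$ be a maximal subset of $\Gamma\cap\{R\leq\ell\leq2R\}$ whose points have mutual distances at least $R/4$ in $\Gamma$. The curvature bound gives $|Z|\leq C\Theta$. Let $\rho$ be the distance to $Z$ in $\Gamma$, and put
\[
Y=\Gamma\cap\{\ell\geq R\},\qquad V(s)=\Area(Y\cap\{\rho<s\}).
\]
We have $\ell\leq2R+\rho$, and $\rho\leq R/4$ where $R\leq\ell\leq2R$. Nearly shortest paths from $Y\cap\{\rho\leq T^{3/4}\}$ to $Z$ therefore stay in the compact set $\Sigma\cap\{3R/4\leq\ell\leq T/2\}$. So shortest geodesics exist, and Lemma~\ref{rays} applies for $s\leq T^{3/4}$.

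Consider any Lipschitz function of $\rho$ on $Y$, with values in $[0,1]$, that equals one for $\rho\leq R$ and vanishes for $\rho\geq T^{3/4}$. When extended by one to $\Sigma\cap\{\ell<R\}$ and by zero outside $\mathcal O$, it satisfies the hypotheses of Proposition~\ref{surface} and Corollary~\ref{three}.

For $T^{1/4}\leq s\leq T^{3/4}$ take $\eta=\min\{1,(s-\rho)_+/(s-R)\}$, so that $(s-\rho)_+\leq s\eta$. Lemma~\ref{rays}, Corollary~\ref{three}, \eqref{sizes} and \eqref{Theta} give
\[
\frac{V(s)}{s^2}\leq\frac34\frac{V(s)}{(s-R)^2}+CN\log T .
\]
Thus $V(s)\leq CNs^2\log T$ in this range. The logarithmic cutoff between $T^{1/2}$ and $T^{3/4}$ has energy at most $CN$. Proposition~\ref{surface}, with \eqref{AH}, now yields
\[
\int_{\Gamma\cap\{\rho<T^{1/2}\}}|A|^2\leq C(N+\Theta).
\]
Here $C\Theta$ accounts for the part where $\ell\leq R$.

Lemma~\ref{rays} therefore improves the area estimate to $V(s)\leq C(N+\Theta)s^2$ for $s\leq T^{1/2}$. We apply Proposition~\ref{surface} once more, with the logarithmic cutoff between $T^{1/4}$ and $T^{1/2}$. After division by $N$, \eqref{sizes} gives
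\[
c\leq\frac C{\log T}+\frac{C\Theta}{N\log T}+CK_1^{-2\kappa}.
\]
Choose $K_1$ so that the last term is less than $c/2$, and let $T\to\infty$. By \eqref{Theta}, this is a contradiction.
\end{proof}

It remains to show that the dimension cannot be raised.

\begin{proof}[Proof of Theorem~\ref{sharp}]
By Fubini's theorem, adding variables preserves \eqref{dstab}. We may thus take $n=4$. For any solution, the stress tensor
\[
S=h^2\bigl((1-r/2)I-\nabla\theta\otimes\nabla\theta\bigr)
\]
is divergence free and satisfies $0\leq S\leq h^2(1-r/2)I$. In $\R^4$ this implies
\[
\divg\frac{Sx}{|x|^2}\geq\frac{\tr S-h^2(2-r)}{|x|^2}=\frac{h^2}{|x|^2}.
\]
Multiplying by $\eta^2$ and integrating by parts, we obtain the Hardy inequality
\begin{equation}\label{hardy}
\int\frac{h^2\eta^2}{|x|^2}\leq4\int h^2|\nabla\eta|^2 .
\end{equation}

Now let $v$ be the saddle solution of Cabr\'e and Terra \cite{CT}, which has the sign of $x_1^2+x_2^2-x_3^2-x_4^2$. Its zero set is a minimal cone with $|A|\leq C/|x|$. At a point of the cone of large norm $s$, Lemma~\ref{barrier} applies with $g=10\log s$. It gives $hr\leq C|x|^{-2}$ wherever $|x|$ is large and $d(x)\leq3\log|x|$. At the remaining points the same bound follows from $r\leq1$ and \eqref{decay}. By \eqref{hardy}, $v$ is $\delta$-stable with $\delta=1/(4C)$.
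\end{proof}

\end{document}
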